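\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{Notation}[theo]{Notation}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\G{\mathbf P}
\def\RR{\mathcal R}
\def\HH{\mathcal H}
\def\CC{\mathcal C}
\def\Law{\operatorname{Law}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Sums of orbit measures and local limits of hives]{Sums of orbit measures, random hives and their local limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Projections of orbit measures of the unitary group are described by random Gelfand--Tsetlin patterns, and their convolutions by random hives. We determine the local limits of random hives. For each value of the mean Hessian there is exactly one tempered ergodic Gibbs measure. Under a nondegeneracy condition on the boundary, a large uniform hive converges to one of these measures near almost every point. This applies to sums of orbit measures and to sums of matrices from the GUE.
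\vspace{0.3cm}\\
{\sc R\'esum\'e.} Les projections de mesures orbitales du groupe unitaire sont d\'ecrites par des tableaux de Gelfand--Tsetlin al\'eatoires, et leurs convolutions par des ruches al\'eatoires. Nous d\'eterminons les limites locales de ces ruches. \`A chaque hessienne moyenne correspond une unique mesure de Gibbs ergodique temp\'er\'ee. Sous une hypoth\`ese de non-d\'eg\'en\'erescence, une grande ruche uniforme converge vers l'une de ces mesures au voisinage de presque tout point.
\end{abstract}
\maketitle

\section{Introduction}

The question of how the eigenvalues of two Hermitian matrices constrain those of their sum goes back to Weyl in 1912. The answer conjectured by Horn was established by Klyachko \cite{Kl} and by Knutson and Tao \cite{KT1}. The question also has a probabilistic form. An orbit measure is the law of $UAU^*$, with $A$ fixed and $U$ Haar distributed, and one wants to understand the projections and the convolutions of such measures.

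Projections are well understood. Baryshnikov \cite{Ba} showed that the spectra of the successive minors form a uniform Gelfand--Tsetlin pattern. Defosseux \cite{De} extended this to all the classical groups, treated convolutions with a rank one orbit in the same way, and showed that a large class of the resulting interlaced processes are determinantal. The determinantal structure gives access to local limits: the sine process on one level (Metcalfe \cite{Me}) and the bead process of Boutillier \cite{Bo} on several levels.

For the convolution of two arbitrary orbits, interlaced patterns have to be replaced by the hives of Knutson and Tao. No determinantal formula is known for them, and the existing results concern their macroscopic behaviour. Narayanan \cite{N1} studied a periodic model, and Narayanan and Sheffield \cite{NS} proved a large deviation principle. Narayanan, Sheffield and Tao \cite{NST} proved that the hive attached to a sum of two GUE matrices concentrates, and Narayanan \cite{N2} proved that it has a limit shape; see also \cite{N3,N4}. The convergence of the local statistics is one of the open problems of \cite{NST}. To our knowledge, no local limit theorem or uniqueness theorem for Gibbs measures was known for this model.

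This paper proves both. We construct a family $\G_s$, $s\in(0,\infty)^3$, of stationary random hives of the whole plane, and show that they are the only tempered ergodic Gibbs measures (theorem \ref{thGibbs}). We then show that they are the local limits of large hives (theorem \ref{thLocal}). The boundary data influence the local law only through the expected Hessian of the hive. Thus $\G_s$ does for sums of matrices what the bead process does for minors.

For gradient models, uniqueness theorems of this kind are due to Funaki and Spohn \cite{FS} and to Sheffield \cite{Sh}, and the local limit theorem for lozenge tilings is due to Aggarwal \cite{Ag}. These works use a uniformly convex interaction or the stability of height functions under maximum and minimum. Hives have neither property, since they are defined by hard constraints on second differences.

We use the geometry of the hive polytope instead. The areas of its facets define a quantity dual to the Hessian, which we call the pressure. Two ergodic Gibbs measures with Hessians $s,s'$ and pressures $\pi,\pi'$ satisfy
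$$\pi\cdot s'+\pi'\cdot s\ge 2 .$$
When equality holds, the equality case of the Brunn--Minkowski inequality forces their local polytopes to be translates of each other. We show that every constraint eventually defines a facet, and deduce that the two measures coincide. Some ingredients are borrowed. Facet volumes of periodic hive polytopes were considered in \cite{N1}. Displacement convexity is due to McCann \cite{Mc}, and was used for uniqueness in infinite volume by Erbar, Huesmann and Lebl\'e \cite{EHL}. The pairing of pressure and Hessian is a discrete form of the compensated compactness of Murat and Tartar \cite{Ta}.

There are two parts. The first one contains the definitions (section 2), the main theorems (section 3) and their applications to random matrices (section 4). The second one contains the proofs of the main theorems. Section 5 introduces the pressure, section 6 describes ergodic Gibbs measures at large scales, section 7 classifies them, and section 8 treats finite hives. Section 9 indicates what is left open. In particular, our convergence holds at almost every location rather than at every location, and we obtain no closed formula for $\G_s$.

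\begin{Notation}
We let $B_R=[-R,R]^2\cap\Z^2$ and $\Delta(\lambda)=\prod_{i<j}(\lambda_i-\lambda_j)$. If $\G,\G'$ are laws of random fields and $W$ is a finite set of indices, $\|\G-\G'\|_W\in[0,1]$ is the total variation distance between their marginals on $W$. Inequalities between vectors are understood coordinatewise.
\end{Notation}

\part{\sc Random matrices}

\section{Sums of orbit measures and hives}

\subsection{Hives}
We view $\Z^2$ as the triangular lattice with edge directions $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$, and we write $D_ah(v)=h(v+e_a)-h(v)$. The letters $a,b,c$ always denote $1,2,3$ in some order. The rhombus $r=(v,c)$, of type $c$, has obtuse vertices $v$, $v-e_c$ and acute vertices $v+e_a$, $v+e_b$. We let $\RR$ be the set of rhombi. The \emph{gap} of a function $h$ at $r$ is
$$g_r(h)=D_aD_bh(v)=h(v)+h(v-e_c)-h(v+e_a)-h(v+e_b).$$
The field $g(h)=(g_r(h))$ determines $h$ up to an affine function. For $s\in\R^3$ we write $s_r=s_c$. The quadratic form
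$$q_s(i,j)=s_3\,ij-\tfrac12(s_2+s_3)\,i^2-\tfrac12(s_1+s_3)\,j^2$$
has gaps $s_r$. Thus the gaps are the coordinates of the discrete Hessian.

\begin{defn}
A hive on a subset of $\Z^2$ is a real function whose gap is nonnegative at every rhombus contained in this subset.
\end{defn}

In the dual picture of \cite{KT1}, the gaps are the edge lengths of a honeycomb. A hive is concave along lattice lines, because
\begin{equation}\label{line}
2h(v)-h(v+e_a)-h(v-e_a)=g_{v,c}(h)+g_{v+e_b,b}(h).
\end{equation}

Let $T=\{y\in\R^2:0\le y_2\le y_1\le1\}$ and $T_n=nT\cap\Z^2$, $n\ge3$. We denote by $\HH(\lambda,\mu,\nu)$ the polytope of hives on $T_n$ such that $h(0,0)=0$ and, for $1\le i\le n$,
$$h(i,0)-h(i-1,0)=\lambda_i,\quad h(n,i)-h(n,i-1)=\mu_i,\quad h(i,i)-h(i-1,i-1)=\nu_i.$$
The piecewise affine interpolation of a hive is concave. Since $D_ah$ is monotone in the directions $e_b$ and $e_c$, the increments of a hive along edges are bounded by the largest modulus of the entries of $\lambda,\mu,\nu$.

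\subsection{The spectrum of a sum}
Let $A$ and $B$ be $n\times n$ Hermitian matrices with strictly decreasing spectra $\lambda$ and $\mu$, and let $U$ be Haar distributed in the unitary group. The spectrum $\nu$ of $A+UBU^*$ has the density
\begin{equation}\label{horn}
c_n\,\frac{\Delta(\nu)}{\Delta(\lambda)\Delta(\mu)}\,\vol\HH(\lambda,\mu,\nu)
\end{equation}
on the hyperplane $\sum\nu_i=\sum\lambda_i+\sum\mu_i$, see \cite{KT2,CZ}. This is the semiclassical limit, in the sense of \cite[Theorem 8.1]{De}, of the hive rule for tensor product multiplicities. By \emph{the hive of the sum} we mean a hive which, given $\nu$, is uniform in $\HH(\lambda,\mu,\nu)$.

\subsection{Gibbs measures}
We consider fields $x\in[0,\infty)^\RR$, with the product topology and the shifts $(\tau_vx)_{w,c}=x_{v+w,c}$. The gap fields of hives on $\Z^2$ form a closed subset.

For a finite $\Lambda\subset\Z^2$, let $\RR(\Lambda)$ be the set of rhombi having a vertex in $\Lambda$. Extending the elements of $\R^\Lambda$ by zero, we put
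$$P_\Lambda(x)=\{\varphi\in\R^\Lambda:\ x_r+g_r(\varphi)\ge0\text{ for all }r\in\RR(\Lambda)\},\qquad Z_\Lambda(x)=\vol P_\Lambda(x).$$
This polytope is bounded, since $\sum_vg_{v,c}(\varphi)=0$ for each $c$. When $Z_\Lambda(x)>0$, let $K_\Lambda(x)$ be the law of $x+g(\varphi)$, with $\varphi$ uniform in $P_\Lambda(x)$. We write $\ell_v(x)=Z_{\{v\}}(x)$. It is the length of the interval in which the value at $v$ can move.

\begin{defn}
A Gibbs measure is a law $\G$ on the gap fields of hives on $\Z^2$ such that all gaps are almost surely positive and $\G K_\Lambda=\G$ for every finite $\Lambda$. It is called tempered if it is invariant under the shifts, $\E x_r<\infty$ for all $r$, and $\E\,\ell_0^{-1}<\infty$. Its Hessian $s(\G)\in\R^3$ and its pressure $\pi(\G)\in\R^3$ are then given by
$$s_c(\G)=\E x_{0,c},\qquad \pi_c(\G)=\lim_{\varepsilon\to0}\varepsilon^{-1}\G(x_{0,c}<\varepsilon).$$
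\end{defn}

The existence of this limit is shown in section 5.

\section{Local limits}

\begin{theo}\label{thGibbs}
For every $s\in(0,\infty)^3$ there is a unique ergodic tempered Gibbs measure $\G_s$ with Hessian $s$. Every tempered Gibbs measure is a mixture of the $\G_s$. Moreover, for every finite $W\subset\RR$,

$(i)$ $\int\|K_{B_R}(x)-\G_s\|_W\,\G_s(dx)\to0$ as $R\to\infty$, so that $\G_s$ is tail trivial;

$(ii)$ the map $s\mapsto\G_s$ is continuous for $\|\cdot\|_W$;

$(iii)$ $\pi(\G_s)\cdot s=1$.
\end{theo}

Now let $h$ be uniform in a polytope $\HH(\lambda,\mu,\nu)$ of full dimension $(n-1)(n-2)/2$. We define its total pressure by
$$\Pi(\lambda,\mu,\nu)=\lim_{\varepsilon\to0}\varepsilon^{-1}\,\P\big(\min_{r\subset T_n}g_r(h)<\varepsilon\big).$$
We view the gaps of $h$ as a field on $\RR$ by giving the value $1$ to the rhombi not contained in $T_n$.

\begin{theo}\label{thLocal}
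Let $h_n$ be uniform in $\HH(\lambda^n,\mu^n,\nu^n)$ and let $x^n$ be its gap field. Suppose that, for some constant $C$,
\begin{equation}\label{hyp}
\max_i\big(|\lambda_i^n|,|\mu^n_i|,|\nu_i^n|\big)\le Cn,\qquad \Pi(\lambda^n,\mu^n,\nu^n)\le Cn^2 .
\end{equation}
Let $W\subset\RR$ be finite.

$(i)$ With $s_n(v)=(\E x^n_{v,c})_{c=1,2,3}$,
$$\lim_{n\to\infty}\frac1{n^2}\sum_{v\in T_n}\big\|\Law(\tau_vx^n)-\G_{s_n(v)}\big\|_W=0 .$$

$(ii)$ Suppose that $n^{-2}\E h_n(n\,\cdot)$ converges on $T$ to a function $H$. Let $S_c=\partial_{e_a}\partial_{e_b}H$ be the second derivatives of this concave function, which exist almost everywhere. Then $S\in(0,\infty)^3$ almost everywhere, and
\begin{equation}\label{conv}
\lim_{n\to\infty}\int_T\big\|\Law(\tau_{\lfloor ny\rfloor}x^n)-\G_{S(y)}\big\|_W\,dy=0 .
\end{equation}
Moreover, for $\psi$ continuous on $T$ and $F$ a bounded measurable function of finitely many gaps,
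\begin{equation}\label{lln}
\frac1{n^2}\sum_{v\in T_n}\psi(v/n)F(\tau_vx^n)\longrightarrow\int_T\psi(y)\,\G_{S(y)}(F)\,dy\quad\text{in probability.}
\end{equation}
\end{theo}

The theorem also holds when $n$ runs along a subsequence. The first bound in (\ref{hyp}) makes the functions $n^{-2}\E h_n(n\,\cdot)$ uniformly Lipschitz, so that $H$ always exists after extraction. No regularity of the limiting spectra or of $H$ is assumed.

\section{Applications to random matrices}

The bound on the pressure holds as soon as the boundary data are uniformly inside the Horn cone, in the following sense.

\begin{lem}
If $\HH(\lambda,\mu,\nu)$ contains a hive $h^*$ whose gaps are all at least $\delta>0$, then $\Pi(\lambda,\mu,\nu)\le n^2/\delta$.
\end{lem}
\begin{proof}
The map $h\mapsto(1-t)h+th^*$ sends the polytope into its subset where all gaps are at least $t\delta$. This subset thus has probability at least $(1-t)^{n^2}\ge1-n^2t$.
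\end{proof}

For random boundary data we use two remarks. First, since theorem \ref{thLocal} holds for every sequence satisfying (\ref{hyp}), the convergence in $(i)$ is uniform over such sequences when $C$ is fixed. Second, if $h$ is conditionally uniform given its boundary, Fatou's lemma gives
\begin{equation}\label{fatou}
\E\,\Pi(\lambda,\mu,\nu)\le\liminf_{\varepsilon\to0}\varepsilon^{-1}\,\P\big(\min_r g_r(h)<\varepsilon\big).
\end{equation}

\begin{cor}
Let $A_n,B_n$ be Hermitian matrices of norm $O(n)$ whose consecutive eigenvalues are at distance at least $2\delta>0$. Let $x^n$ be the gap field of the hive of the sum $A_n+UB_nU^*$, let $\nu$ be the spectrum of this sum, and let $s_n(v)=(\E[x^n_{v,c}\,|\,\nu])_c$. Then, for every finite $W$,
$$\frac1{n^2}\sum_{v\in T_n}\big\|\Law(\tau_vx^n\,|\,\nu)-\G_{s_n(v)}\big\|_W\longrightarrow0\quad\text{in probability.}$$
\end{cor}
\begin{proof}
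By (\ref{horn}), the hive has a density proportional to $\Delta(\nu)$ on the polytope of hives with two prescribed sides $\lambda,\mu$, whose dimension is $n(n-1)/2$. The spacings on the sides of $q_{(\delta,\delta,\delta)}$ are $2\delta$. Hence this polytope contains a hive
$$h^*(i,j)=q_{(\delta,\delta,\delta)}(i,j)+f_1(i)+f_2(j),\qquad f_1,f_2\text{ concave},$$
and the gaps of $h^*$ are at least $\delta$. The map $h\mapsto(1-t)h+th^*$ multiplies volumes by $(1-t)^{n(n-1)/2}$, and multiplies $\Delta(\nu)$ by at least the same factor. So all gaps are at least $t\delta$ with probability at least $1-n^2t$, and (\ref{fatou}) gives $\E\Pi\le n^2/\delta$. Therefore (\ref{hyp}) holds with probability close to $1$ when $C$ is large.
\end{proof}

Consider now independent matrices $A_n,B_n$ with densities proportional to $\exp(-\operatorname{tr}A^2/2\sigma_1^2n)$ and $\exp(-\operatorname{tr}B^2/2\sigma_2^2n)$, where $\sigma_1,\sigma_2>0$ are fixed. The hive $h_n$ of their sum is the GUE hive of \cite{NST}. The main theorem of \cite{N2} states that $n^{-2}h_n(n\,\cdot)$ converges in probability to a deterministic function $H$ on $T$.

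\begin{cor}
The gap field of the GUE hive satisfies (\ref{conv}) and (\ref{lln}), with $S_c=\partial_{e_a}\partial_{e_b}H$.
\end{cor}
\begin{proof}
By (\ref{horn}), $h_n$ has a density proportional to
$$\Delta(\lambda)\Delta(\mu)\Delta(\nu)\exp\big(-|\lambda|^2/2\sigma_1^2n-|\mu|^2/2\sigma_2^2n\big)$$
on the cone of hives vanishing at $0$. Let $\lambda^*,\mu^*$ be the first two sides of $q_{(1,1,1)}$. The translation by $\varepsilon q_{(1,1,1)}$ maps the cone onto its subset where all gaps are at least $\varepsilon$, and it increases the three Vandermonde factors. By Jensen's inequality this subset has probability at least $\exp(-\varepsilon\E X-O_n(\varepsilon^2))$, where
$$X=\langle\lambda,\lambda^*\rangle/\sigma_1^2n+\langle\mu,\mu^*\rangle/\sigma_2^2n .$$
As $\E|X|=O(n^2)$, (\ref{fatou}) gives $\E\Pi=O(n^2)$. The norms of $A_n$ and $B_n$ are $O(n)$ with probability tending to $1$. The rescaled hives are then uniformly Lipschitz, so their conditional means given the boundary converge uniformly to $H$ in probability. Thus, outside an event of arbitrarily small probability, the boundary data satisfy the hypotheses of theorem \ref{thLocal} $(ii)$ uniformly. We apply this theorem conditionally and average over the boundary.
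\end{proof}

\part{\sc Gibbs measures}

\section{The pressure}

Let $\Lambda$ be finite and $Z_\Lambda(x)>0$. Each facet of $P_\Lambda(x)$ lies in one of the hyperplanes $\{x_r+g_r=0\}$ of $\R^\Lambda$. We fix an order on $\RR$ and attach the facet to the first such rhombus. We put
$$p^\Lambda_r(x)=\frac{\text{area of the facet attached to }r}{|g_r|\,Z_\Lambda(x)},$$
where $|g_r|$ is the Euclidean norm of the linear form $g_r$ on $\R^\Lambda$. We let $p_r^\Lambda(x)=0$ when no facet is attached to $r$, and the area of a point is $1$.

We say that $r$ is \emph{tied} if another rhombus defines the same hyperplane. If the four vertices of $r$ are in $\Lambda$, no other $g_{r'}$ is proportional to $g_r$ on $\R^\Lambda$, so $r$ is not tied. Under a Gibbs measure there is almost surely no tie at all. Indeed a tie forces $x_r=\pm x_{r'}$, and this event is seen to be null by resampling a set containing both rhombi.

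\begin{lem}\label{pressure}
With $p=p^\Lambda(x)$, and sums over $r\in\RR(\Lambda)$,

$(i)$ $\sum p_r\,g_r(\varphi)=0$ for all $\varphi\in\R^\Lambda$, and $\sum p_rx_r=|\Lambda|$;

$(ii)$ $\log Z_\Lambda(x')\le\log Z_\Lambda(x)+\sum p_r(x'_r-x_r)$ for all $x'$;

$(iii)$ if $r$ is not tied and $v\in\Lambda$ is a vertex of $r$, then $p_r=\int p_r^{\{v\}}\,dK_\Lambda(x)$.
\end{lem}
\begin{proof}
Among the constraints having a given inner normal, keep only the first of the tightest ones at $x$. The volume of the resulting polytope is a function of the right-hand sides. It equals $Z_\Lambda$ at $x$ and dominates $Z_\Lambda$ everywhere. It is log-concave by the Brunn--Minkowski inequality, and it is differentiable at $x$ with logarithmic gradient $p$ (see \cite[Section 7.5]{Sc}). This gives $(ii)$. Invariance under translations and homogeneity give $(i)$.

For $(iii)$, integrate first over $\varphi(v)$. The integral of $p_r^{\{v\}}$ over a fibre is $1$ if the constraint $r$ provides an endpoint of this fibre, and $0$ otherwise, apart from a null set of fibres. The total is therefore the volume of the projection of the facet along the $v$-axis. Since the coefficient of $\varphi(v)$ in $g_r$ is $\pm1$, this volume is the area of the facet divided by $|g_r|$.
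\end{proof}

These definitions and this lemma also apply to $\HH(\lambda,\mu,\nu)$. One takes for $\Lambda$ the set of interior vertices of $T_n$, and replaces $\RR(\Lambda)$ by the set of rhombi contained in $T_n$. Differentiating the volume when all right-hand sides decrease by $\varepsilon$, we get $\Pi=\sum_rp_r$.

A vertex $v$ belongs to twelve rhombi, so that $\sum_{r\ni v}p_r^{\{v\}}=2/\ell_v$. Under $K_{\{v\}}$, the gap of each of these rhombi is uniform on an interval of length $\ell_v$. So, for any random field invariant under $K_{\{v\}}$ and any $r\ni v$,
\begin{equation}\label{small}
\P(x_r<\varepsilon)\le\varepsilon\,\E\,\ell_v^{-1}.
\end{equation}
For a tempered Gibbs measure, dominated convergence shows in the same way that the pressure exists, and that for $r=(w,c)$
\begin{equation}\label{mean}
\pi_c=\E\,p_r^{\{v\}}=\E\,p_r^\Lambda\qquad\text{whenever }r\ni v,\ r\in\RR(\Lambda).
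\end{equation}
The second equality is lemma \ref{pressure} $(iii)$.

We shall use the following continuity property. At a field $x$ which is positive on $\RR(\Lambda)$, the uniform law on $P_\Lambda(x)$ depends continuously on $x$ in total variation. Suppose that all the vertices of the rhombi of $W$ are in $\Lambda$, and that $x$ is a gap field on $W$. Then $x=g(\sigma x)$ on $W$, for a fixed linear map $\sigma:\R^W\to\R^\Lambda$. The marginal of $K_\Lambda(x)$ on $W$ is thus the image under $g$ of the uniform law on $P_\Lambda(x)+\sigma x$. Hence
\begin{equation}\label{cont}
x\mapsto K_\Lambda(x)\ \text{ is continuous for }\|\cdot\|_W\text{ at such fields.}
\end{equation}

\begin{lem}\label{compact}
Let $V_k$ be squares whose sides tend to infinity, and let $V_k^+=V_k+B_3$. Let $x^k$ be a random field which is a gap field on $\RR(V_k^+)$ and whose law is invariant under $K_{V_k^+}$. Suppose that, for some $S,p\in\R^3$ and each $c$,
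$$\limsup_k\frac1{|V_k|}\sum_{v\in V_k}\E x^k_{v,c}\le S_c,\qquad\limsup_k\frac1{|V_k|}\sum_{v\in V_k}\E\,p^{\{v\}}_{v,c}(x^k)\le p_c .$$
Then the laws $|V_k|^{-1}\sum_{v\in V_k}\Law(\tau_vx^k)$ are tight. Every limit point $\G$ is a tempered Gibbs measure with $s(\G)\le S$ and $\pi(\G)\le p$.
\end{lem}
\begin{proof}
Tightness follows from the first bound. A limit point is shift invariant and is carried by gap fields. By lemma \ref{pressure} $(iii)$ and the second bound, the average of $\E\ell_v^{-1}$ over $V_k$, minus a boundary layer of bounded width, is bounded. By (\ref{small}), all gaps are positive under $\G$. The kernels $K_\Lambda$ are weakly continuous at positive fields, so $\G$ is a Gibbs measure. Finally, $p_r^{\{v\}}$ coincides in the absence of ties with a lower semicontinuous function. Fatou's lemma then gives the two inequalities, and the finiteness of $\E\ell_0^{-1}$.
\end{proof}

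\section{Ergodic Gibbs measures at large scales}

We start with two deterministic facts. The first one is the product rule
\begin{multline}\label{product}
g_{v,c}(\Phi u)=\Phi(v)\,g_{v,c}(u)+D_a\Phi(v)\,D_bu(v+e_a)\\+D_b\Phi(v)\,D_au(v+e_b)+D_aD_b\Phi(v)\,u(v-e_c).
\end{multline}

\begin{lem}\label{gradient}
Let $h$ be a hive on $B_{3R}$, let $q$ be the sum of $q_s$ and an affine function, and let $u=q-h$. If $|u|\le\varepsilon R^2$ on $B_{3R}$, with $R^{-2}\le\varepsilon\le1/4$, then $|D_au|\le C(1+|s|)\sqrt\varepsilon R$ on $B_{2R}$, where $C$ is an absolute constant.
\end{lem}
\begin{proof}
By (\ref{line}), $D_ah(v)$ lies between the slopes of two chords of $h$ of length $k=\lceil\sqrt\varepsilon R\rceil$. These slopes differ from $D_aq(v)$ by at most $2\varepsilon R^2/k+O(|s|k)$.
\end{proof}

In the rest of this section $\G$ is an ergodic tempered Gibbs measure with Hessian $s$ and pressure $\pi$. The field $x=g(h)$ has law $\G$, and $u=q_s-h$.

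\begin{lem}\label{flat}
Almost surely $u(v)=o(|v|^2)$ and $D_au(v)=o(|v|)$ as $|v|\to\infty$.
\end{lem}
\begin{proof}
Write $D_a^kf=f(\cdot+ke_a)-f$. Up to a sign, $D_a^kD_b^lh(v)$ is the sum of the gaps of type $c$ over a parallelogram. The multiparameter ergodic theorem \cite[Chapter 6]{Kr} applies to the dilates of each parallelogram with rational vertices. Since the gaps are nonnegative, it follows by monotonicity that $D_a^kD_b^lu(v)=o(R^2)$ uniformly for $|v|,|k|,|l|\le R$.

The same bound holds for $D_a^kD_a^lu$, because
$$D_a^lf(v)=-D_b^lf(v+le_a)-D_c^lf(v+le_a+le_b).$$
Hence $M(R)=\max_{|k|\le R}|u(ke_a)-u(0)|$ satisfies $M(R)\le2M(\lceil R/2\rceil)+o(R^2)$, which implies $M(R)=o(R^2)$. The identity
$$u(k,l)=u(k,0)+u(0,l)-u(0,0)+D_1^kD_2^lu(0,0)$$
gives the first statement, and lemma \ref{gradient} gives the second.
\end{proof}

\begin{lem}\label{upper}
We have $\pi\cdot s\le1$.
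\end{lem}
\begin{proof}
Fix $\eta\in(0,1)$ and a smooth function $\chi:\R^2\to[0,1]$, supported in $(-1,1)^2$ and equal to $1$ on $[-1+\eta,1-\eta]^2$. Let $\Phi=\chi(\cdot/R)$ and $p=p^{B_R}(x)$. We apply lemma \ref{pressure} $(i)$ to $\varphi=\Phi u$. By (\ref{product}) and lemma \ref{flat},
$$\sum_{r=(v,c)}p_r\Phi(v)s_c\le\sum_rp_rx_r+\varepsilon_R\sum_rp_r=|B_R|+\varepsilon_R\sum_rp_r,$$
where $\varepsilon_R\to0$ almost surely. We may clearly assume $\varepsilon_R\le\max_cs_c$. By lemma \ref{pressure} $(iii)$, each $p_r$ is a conditional expectation of $p_r^{\{v\}}$. The variables $R^{-2}\sum_rp_r$ are therefore uniformly integrable. Taking expectations and using (\ref{mean}), we get $(1-\eta)^2\,\pi\cdot s\le1$.
\end{proof}

A constraint can be redundant in a finite volume. The next proposition shows that it does not remain so when the volume grows.

\begin{prop}\label{facet}
For every rhombus $r_0$, almost surely $p^{B_L}_{r_0}(x)>0$ for all large $L$. In particular the three coordinates of $\pi$ are positive.
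\end{prop}
\begin{proof}
It is enough to find a finitely supported $\varphi$ such that $x+g(\varphi)$ is negative at $r_0$ and positive everywhere else. Indeed the segment $[0,\varphi]$ then crosses the hyperplane of $r_0$ at a point where all other constraints are strict. Below, $\chi:\R^2\to[0,1]$ is smooth, equal to $1$ on $[-1,1]^2$ and supported in $[-2,2]^2$.

\emph{First step: the constant field $s$.} By symmetry we may assume that the short diagonal of $r_0$ is $[0,e_1]$. Let
$$w(i,j)=\min(0,i-1,j)+\min(0,-i,-j)-\min(0,j).$$
The function $\min(0,i,j)$ has gap $1$ at the rhombi whose short diagonal lies on one of the three rays $\R_+e_c$, and gap $0$ elsewhere. The same holds for $\min(0,-i,-j)$ with the opposite rays, and for $\min(0,j)$ with the line $\R e_1$. Hence $g_{r_0}(w)=-1$ and all the other gaps of $w$ are nonnegative.

Fix $M>\max_cs_c$. Since $w$ is Lipschitz, (\ref{product}) shows that $\varphi_1=M\chi(\cdot/R')w$ has gaps $M\chi(v/R')g_{v,c}(w)+O(M/R')$. For $R'$ large, $s+g(\varphi_1)$ is thus negative at $r_0$ and positive elsewhere.

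\emph{Second step: making $x$ constant in a large box.} Let $\psi:\R^2\to(0,1]$ be smooth, equal to $1$ on $[-1,1]^2$ and to $|y|^{-6}$ for $|y|\ge3$. For $\Phi=\psi(\cdot/R)$, the differences of order $j=1,2$ of $\Phi$ near $v$ are $O(\Phi(v)(R+|v|)^{-j})$. By (\ref{product}) and lemma \ref{flat}, if $R$ is large enough, then for all $r=(v,c)$
$$x_r+g_r(\Phi u)\ge(1-\Phi(v))\,x_r+\tfrac12\Phi(v)\,s_c>0 .$$
Moreover $x_r+g_r(\Phi u)=s_c$ when $r\subset B_R$. We fix such an $R$, with $R>2R'+5$.

It remains to truncate. By (\ref{small}) and the Borel--Cantelli lemma, $x_{v,c}\ge|v|^{-3}$ when $|v|$ is large. Let $\varphi_2=\chi(\cdot/L)\Phi u$. The field $x+g(\varphi_2)$ equals $x+g(\Phi u)$ on the rhombi contained in $B_L$, and equals $x$ outside $\RR(B_{2L})$. On the remaining rhombi, (\ref{product}) bounds it from below by
$$\tfrac12x_r-O_R(L^{-6})\ge\tfrac12(4L)^{-3}-O_R(L^{-6}),$$
which is positive for $L$ large. So $x+g(\varphi_2)$ is positive everywhere and equals $s$ in $B_R$. The function $\varphi=\varphi_1+\varphi_2$ has the required property. The last assertion follows from (\ref{mean}).
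\end{proof}

\section{Classification of Gibbs measures}

\subsection{The Brunn--Minkowski deficit}
When $Z_\Lambda(x)$ and $Z_\Lambda(x')$ are positive, we let
$$\delta_\Lambda(x,x')=\log Z_\Lambda\Big(\frac{x+x'}2\Big)-\frac12\log Z_\Lambda(x)-\frac12\log Z_\Lambda(x').$$
The polytope $P_\Lambda(\frac{x+x'}2)$ contains $\frac12(P_\Lambda(x)+P_\Lambda(x'))$. By the Brunn--Minkowski theorem \cite[Theorem 7.1.1]{Sc}, $\delta_\Lambda(x,x')\ge0$, and equality implies that $P_\Lambda(x')$ is a translate of $P_\Lambda(x)$. Applying lemma \ref{pressure} $(ii)$ at $x$ and at $x'$, and then $(i)$, we also get
\begin{equation}\label{bregman}
4\,\delta_\Lambda(x,x')\le\sum_rp^\Lambda_r(x)\,x'_r+\sum_rp^\Lambda_r(x')\,x_r-2|\Lambda| .
\end{equation}

\begin{lem}\label{coupling}
Let $\Lambda_1,\dots,\Lambda_m$ be subsets of $\Lambda$ such that the sets $\RR(\Lambda_j)$ are disjoint. There is a coupling $(z,z')$ of $K_\Lambda(x)$ and $K_\Lambda(x')$ such that
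$$\E\sum_j\delta_{\Lambda_j}(z,z')\le\delta_\Lambda(x,x').$$
\end{lem}
\begin{proof}
For a function $\xi$ on $\Lambda\setminus\bigcup_j\Lambda_j$, let $f(\xi)=\prod_jZ_{\Lambda_j}(x+g(\xi))$ if $x+g(\xi)$ is nonnegative on $\RR(\Lambda)\setminus\bigcup_j\RR(\Lambda_j)$, and $f(\xi)=0$ otherwise. Then $\int f=Z_\Lambda(x)$. Define $f'$ and $f''$ in the same way from $x'$ and $(x+x')/2$.

Let $\xi,\xi'$ have densities proportional to $f,f'$. Write $\mathrm{Ent}=-\int\rho\log\rho$ for the entropy of a variable with density $\rho$. McCann's theorem \cite{Mc} states that two variables with compact supports and finite entropies can be coupled so that their midpoint $\xi''$ has a density and satisfies $2\,\mathrm{Ent}(\xi'')\ge\mathrm{Ent}(\xi)+\mathrm{Ent}(\xi')$. By definition of the deficits,
$$\log f''(\xi'')=\tfrac12\log f(\xi)+\tfrac12\log f'(\xi')+\sum_j\delta_{\Lambda_j}(x+g(\xi),x'+g(\xi')).$$
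Jensen's inequality gives $\log\int f''\ge\E\log f''(\xi'')+\mathrm{Ent}(\xi'')$, and the analogous relations for $f$ and $f'$ are equalities. So the expectation of the last sum is at most $\delta_\Lambda(x,x')$. We obtain $z$ and $z'$ by sampling the values in the $\Lambda_j$ uniformly, given $\xi$ and $\xi'$. This does not change the $\delta_{\Lambda_j}$.
\end{proof}

\subsection{Comparison of two ergodic measures}

\begin{prop}\label{compare}
Let $\G,\G'$ be ergodic tempered Gibbs measures with Hessians $s,s'$ and pressures $\pi,\pi'$. Then
$$\pi\cdot s'+\pi'\cdot s\ge2,$$
with equality if and only if $\G=\G'$. Moreover $\G$ satisfies properties $(i)$ and $(iii)$ of theorem \ref{thGibbs}.
\end{prop}
\begin{proof}
Let $x,x'$ be independent with laws $\G,\G'$, and let $\Lambda=B_L$. The set $\RR(\Lambda)$ contains $|\Lambda|+O(L)$ rhombi of each type. By (\ref{bregman}), (\ref{mean}) and independence,
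$$0\le4\,\E\,\delta_\Lambda(x,x')\le|\Lambda|\,(\pi\cdot s'+\pi'\cdot s-2)+O(L).$$
This proves the inequality. Taking $\G'=\G$ and using lemma \ref{upper}, we get $\pi\cdot s=1$. So equality holds when $\G=\G'$.

Suppose now that equality holds, so that $\E\,\delta_\Lambda(x,x')=O(L)$. Fix a finite $W$ and $\varepsilon>0$. By proposition \ref{facet} there is a box $B$, containing all the vertices of the rhombi of $W$, such that $p_r^B(x)>0$ for all $r\in W$ with probability greater than $1-\varepsilon$. We choose compact sets $\CC,\CC'$ of positive gap fields on $\RR(B)$, with $\G(\CC)$ and $\G'(\CC')$ at least $1-\varepsilon$, such that $p_r^B>0$ on $\CC$ for all $r\in W$.

Let $z\in\CC$ and $z'\in\CC'$ satisfy $\delta_B(z,z')=0$. Then $P_B(z')=P_B(z)+t$ for some $t\in\R^B$. For $r\in W$, the first polytope, like the second, thus has a facet with inner normal $g_r$. No other constraint has this normal, so this facet lies in $\{z'_r+g_r=0\}$. Therefore $z'_r+g_r(\varphi+t)=z_r+g_r(\varphi)$ for all $\varphi$, and $K_B(z)$ and $K_B(z')$ have the same marginal on $W$. By (\ref{cont}) and compactness, there exists $\kappa>0$ such that
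\begin{equation}\label{stab}
\|K_B(z)-K_B(z')\|_W\le\varepsilon+\kappa^{-1}\delta_B(z,z'),\qquad z\in\CC,\ z'\in\CC'.
\end{equation}

We place in $\Lambda$ translates $\Lambda_j=B+v_j$, $1\le j\le m$, with disjoint sets $\RR(\Lambda_j)$ and with $m$ of order $L^2$. Let $W_j=W+v_j$. For fixed $x,x'$, let $(z,z')$ be the coupling of lemma \ref{coupling}. Since $K_\Lambda=K_\Lambda K_{\Lambda_j}$,
$$\|K_\Lambda(x)-K_\Lambda(x')\|_{W_j}\le\E\,\|K_{\Lambda_j}(z)-K_{\Lambda_j}(z')\|_{W_j}.$$
By (\ref{stab}), the sum of these terms over $j$ is at most
$$m\varepsilon+\kappa^{-1}\delta_\Lambda(x,x')+\sum_j\big(\P(\tau_{v_j}z\notin\CC)+\P(\tau_{v_j}z'\notin\CC')\big).$$
This bound involves only the marginals of the coupling. Integrating over $x$ and $x'$, we obtain
\begin{equation}\label{average}
\frac1m\sum_j\E\,\|K_\Lambda(x)-K_\Lambda(x')\|_{W_j}\le3\varepsilon+O(1/L).
\end{equation}
Each term on the left is at least $\|\G-\G'\|_W$, by the Gibbs property and stationarity. Hence $\G=\G'$.

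Integrating over $x'$ inside the norm in (\ref{average}), we also find a box $\Lambda'=\Lambda-v_j$ such that $\E\|K_{\Lambda'}(x)-\G\|_W\le4\varepsilon$. By convexity this expectation does not increase when $\Lambda'$ is enlarged. This gives property $(i)$.
\end{proof}

The following criterion will identify all the limits that we meet.

\begin{prop}\label{criterion}
Let $\G$ be a tempered Gibbs measure and let $S\ge s(\G)$. Then $\pi(\G)\cdot S\ge1$. If equality holds, then $\G$ is ergodic and $s(\G)=S$.
\end{prop}
\begin{proof}
The ergodic component of a field is determined by spatial averages of local functions, which are insensitive to a change of finitely many gaps. Hence almost all the ergodic components of $\G$ are Gibbs measures, and they are tempered. Let $(s,\pi)$ and $(s',\pi')$ be the Hessians and pressures of two components drawn independently. By proposition \ref{compare},
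$$\pi(\G)\cdot S\ge\pi(\G)\cdot s(\G)=\tfrac12\,\E[\pi\cdot s'+\pi'\cdot s]\ge1 .$$
If equality holds, the two components coincide almost surely, so $\G$ is ergodic. Then $s(\G)=S$, because the coordinates of $\pi(\G)$ are positive by proposition \ref{facet}.
\end{proof}

\subsection{Proof of theorem \ref{thGibbs}}
Let $s\in(0,\infty)^3$, viewed as a constant field, and let $x^L$ have law $K_{B_L}(s)$. The sum of the gaps of a given type over $\RR(B_L)$ is the same for $x^L$ as for $s$. By lemma \ref{pressure}, we also have $\sum_rp_r^{B_L}(s)s_r=|B_L|$. Along a subsequence, lemma \ref{compact} therefore applies to the squares $B_{L-3}$, with $S=s$ and a vector $p$ such that $p\cdot s\le1$. By proposition \ref{criterion}, a limit point is ergodic with Hessian $s$. This proves existence.

If $\G$ and $\G'$ are ergodic and tempered with the same Hessian $s$, then $\pi\cdot s=\pi'\cdot s=1$. So $\G=\G'$ by proposition \ref{compare}, which also gives $(i)$ and $(iii)$. The statement on mixtures is the ergodic decomposition.

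Finally let $s_k\to s\in(0,\infty)^3$. By $(iii)$ the pressures of the $\G_{s_k}$ are bounded. By lemma \ref{compact}, this sequence is tight and its limit points satisfy $s(\G)\le s$ and $\pi(\G)\cdot s\le1$. So they are equal to $\G_s$. The Gibbs property and (\ref{cont}) turn this weak convergence into convergence for $\|\cdot\|_W$. \qed

\section{Proof of theorem \ref{thLocal}}

We first prove $(ii)$. Let $\bar h_n=\E h_n$ and $\bar x^n=\E x^n$, and let $p^n_r$ be the pressures of the polytope $\HH(\lambda^n,\mu^n,\nu^n)$. We consider the following measures on $T$, where the sums are over the rhombi contained in $T_n$:
$$m_n^c=\frac1{n^2}\sum_vp^n_{v,c}\,\delta_{v/n},\qquad w_n=\frac1{n^2}\sum_{v,c}p^n_{v,c}\,\bar x^n_{v,c}\,\delta_{v/n}.$$
The masses of the $m_n^c$ are bounded by (\ref{hyp}). Since $\bar h_n$ belongs to the polytope, lemma \ref{pressure} $(i)$ shows that the mass of $w_n$ is $(n-1)(n-2)/2n^2$. It is enough to argue along a subsequence for which $m_n^c\to m^c$ and $w_n\to w$ weakly. Then
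\begin{equation}\label{mass}
w(T)=1/2=\text{area}(T).
\end{equation}

Let $Q_\rho=y+[-\rho,\rho]^2$. By the theorems of Alexandrov and of Lebesgue--Besicovitch \cite{EG}, almost every interior point $y$ has the following properties. The function $H$ has a second order Taylor expansion at $y$. The ratios $m^c(Q_\rho)/4\rho^2$ and $w(Q_\rho)/4\rho^2$ have finite limits $\hat p_c(y)$ and $\hat w(y)$ as $\rho\to0$, and $\hat w$ is the density of the absolutely continuous part of $w$. We fix such a point.

Let $q_n(v)$ be $n^2$ times the value of the Taylor polynomial at $v/n$, and let $u_n=q_n-\bar h_n$. Then $g_r(u_n)=S_r(y)-\bar x_r^n$. The convergence to $H$ is uniform, so lemma \ref{gradient} provides a function $\varepsilon(\rho)$, tending to $0$ with $\rho$, such that for $n$ large enough
\begin{equation}\label{close}
|u_n|\le\varepsilon(\rho)\,(\rho n)^2,\qquad|D_au_n|\le\varepsilon(\rho)\,\rho n\qquad\text{on }nQ_{2\rho}.
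\end{equation}

\emph{First step: the local limit points.} Fix $\eta\in(0,1)$. Let $\Phi(v)=\chi((v/n-y)/\rho)$, where $\chi$ is smooth with values in $[0,1]$, equal to $1$ on $[-1,1]^2$ and supported in $[-1-\eta,1+\eta]^2$. Summing by parts twice and using (\ref{close}), we get
$$\Big|\sum_v\Phi(v)\,g_{v,c}(u_n)\Big|\le C_\eta\,\varepsilon(\rho)\,(\rho n)^2 .$$
Since the gaps are nonnegative and $\eta$ is arbitrary, the average of $\bar x^n_{v,c}$ over $nQ_\rho$ is at most $S_c(y)+o(1)$ when $n\to\infty$ and then $\rho\to0$. In the same limit the average of $p^n_{v,c}$ is at most $\hat p_c(y)+o(1)$, and $p^n_{v,c}=\E\,p^{\{v\}}_{v,c}(x^n)$ by lemma \ref{pressure} $(iii)$.

Lemma \ref{compact} therefore applies to the squares $V_k=n_kQ_{\rho_k}\cap\Z^2$, whenever $\rho_k\to0$ and $n_k$ is large enough in terms of $\rho_k$. Every limit point $\G$ is a tempered Gibbs measure with $s(\G)\le S(y)$ and $\pi(\G)\le\hat p(y)$. In particular $S(y)\in(0,\infty)^3$, and by proposition \ref{criterion}
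\begin{equation}\label{lower}
1\le\pi(\G)\cdot S(y)\le\hat p(y)\cdot S(y).
\end{equation}

\emph{Second step: the reverse inequality.} We now take $\chi$ equal to $1$ on $[-1+\eta,1-\eta]^2$ and supported in $(-1,1)^2$. By lemma \ref{pressure} $(i)$, $\sum_rp_r^n\,g_r(\Phi u_n)=0$. We expand this identity with (\ref{product}), bound the error terms with (\ref{close}), and let $n\to\infty$. This gives
$$\sum_cS_c(y)\,m^c(Q_{(1-\eta)\rho})\le w(Q_\rho)+C_\eta\,\varepsilon(\rho)\sum_cm^c(Q_\rho).$$
Dividing by $4\rho^2$, and letting $\rho\to0$ and then $\eta\to0$, we obtain $\hat p(y)\cdot S(y)\le\hat w(y)$.

With (\ref{lower}), this shows that $\hat w\ge1$ almost everywhere. By (\ref{mass}), $\hat w=1$ almost everywhere. So, for almost every $y$, equality holds in (\ref{lower}) for every limit point $\G$, and proposition \ref{criterion} gives $\G=\G_{S(y)}$.

\emph{Third step: removing the average.} Let $B$ be a box containing the vertices of the rhombi of $W$. When $v$ is far enough from the boundary of $T_n$, the Gibbs property gives
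$$\|\Law(\tau_vx^n)-\G_{S(y)}\|_W\le\E\,\|K_B(\tau_vx^n)-\G_{S(y)}\|_W .$$
By (\ref{cont}) and the first two steps, the average of the right-hand side over $v\in nQ_\rho$ tends to $\int\|K_B(x)-\G_{S(y)}\|_W\,\G_{S(y)}(dx)$ when $n\to\infty$ and then $\rho\to0$. This integral is arbitrarily small for $B$ large, by theorem \ref{thGibbs} $(i)$.

Let $E_n:T\to[0,1]$ be the integrand in (\ref{conv}). The function $S$ is approximately continuous at almost every point. Using theorem \ref{thGibbs} $(ii)$, we conclude that for almost every $y$
$$\lim_{\rho\to0}\,\limsup_{n\to\infty}\frac1{4\rho^2}\int_{Q_\rho}E_n=0 .$$
Every weak limit point of $(E_n)$ in $L^2(T)$ thus vanishes at almost all of its Lebesgue points. This proves (\ref{conv}).

For (\ref{lln}), let $F_k=|B_k|^{-1}\sum_{v\in B_k}F\circ\tau_v$. Replacing $F$ by $F_k$ changes the left-hand side by $o(1)$. By (\ref{conv}), the upper limit of the $L^1$ distance between the two sides is at most
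$$\|\psi\|_\infty\int_T\G_{S(y)}\big(|F_k-\G_{S(y)}(F)|\big)\,dy .$$
This tends to $0$ as $k\to\infty$, by the ergodic theorem.

It remains to prove $(i)$. It is enough to do so along a subsequence for which $H$ exists. By (\ref{conv}), after a further extraction, $x^n_{\lfloor ny\rfloor,c}$ converges in law for almost every $y$ to a variable with mean $S_c(y)$. The laws of these gaps are log-concave, being affine images of uniform laws on convex bodies. A tight family of log-concave laws on $\R$ has uniformly exponential tails, so the means converge: $s_n(\lfloor ny\rfloor)\to S(y)$. Now $(i)$ follows from (\ref{conv}) and theorem \ref{thGibbs} $(ii)$. \qed

\section{Concluding remarks}

\subsection{Periodic hives}
In the model of \cite{N1}, $\varphi$ is uniform among the functions on $(\Z/n\Z)^2$, taken modulo constants, such that $s+g(\varphi)\ge0$. The field $s+g(\varphi)$ is stationary with mean $s$, and lemma \ref{pressure} $(i)$ becomes $\sum_rp_rs_r=n^2-1$. By lemma \ref{compact} and proposition \ref{criterion}, this field converges in law to $\G_s$, for every $s\in(0,\infty)^3$.

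\subsection{Questions left open}
The proofs give no rate of convergence, and say nothing about a prescribed point of $T$ or about Gibbs measures with infinite pressure. Erasing the constraints of one type turns hives into Gelfand--Tsetlin patterns, so we expect $\G_s$ to converge to the bead process when one coordinate of $s$ tends to infinity. We have not proved this. Nor have we treated the orthogonal and symplectic orbits of \cite{De}, or integer hives, to which the Brunn--Minkowski argument does not apply as it stands.

\end{document}
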